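\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Sp}{\mathscr{E}}
\newcommand{\Dip}{\mathcal{D}}
\newcommand{\Typ}{\mathcal{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\Lloc}{L^1_{\mathrm{loc}}}

\title{Lower-Tail Large Deviations of the Directed Landscape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\LL$ be the directed landscape and let $\LL_N:=\frac1N\LL(N\,\cdot)$ be its hyperbolic rescaling. Das, Dauvergne and Vir\'ag established a metric-level Large Deviation Principle (LDP) for $\LL_N$ at speed $N$, which governs upper tails, and predicted a second one at speed $N^2$, which governs lower tails. We prove the second principle, with matching bounds for compact sets, open sets and lower-tail events. The rate function is the integral of a local density. For a single height function $h$ this density equals $\frac{4\sqrt3}{5\pi}(\frac14h_x^2-h_t)_+^{5/2}$. As consequences we obtain the lower tail of the KPZ fixed point for general initial conditions, and a spacetime limit shape under one-point conditioning.
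\end{abstract}

\maketitle

\section{Introduction}

This article concerns the large deviations of the directed landscape of Dauvergne, Ortmann and Vir\'ag \cite{DOV}. Write $z=(x,t)$ for a point of the plane, and let $\R^4_\uparrow$ be the set of \textbf{pairs} $u=(x,s;y,t)$ with $s<t$. The directed landscape is a random continuous function $\LL:\R^4_\uparrow\to\R$. Its restrictions to non-overlapping time intervals are independent, and $e=\LL$ obeys the composition law
\begin{equation}\label{eq:comp}
e(x,r;y,t)=\max_{x'\in\R}\big\{e(x,r;x',s)+e(x',s;y,t)\big\},\qquad r<s<t .
\end{equation}
One thinks of $\LL(z;z')$ as the largest weight of a directed path from $z$ to $z'$. The height function $(y,t)\mapsto\max_x\{f(x)+\LL(x,0;y,t)\}$ is the KPZ fixed point started from $f$ \cite{MQR,NQR}. The landscape is the conjectural scaling limit of the whole Kardar--Parisi--Zhang (KPZ) class. Convergence is known, among other cases, for exponential Last Passage Percolation (LPP) \cite{DV} and for the colored exclusion process \cite{ACH}.

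For real $N\ge1$ set $\LL_N(u):=\frac1N\LL(Nu)$. As $N\to\infty$, this converges to the Dirichlet metric
\[
d(x,s;y,t):=-\frac{(y-x)^2}{t-s},
\]
and height functions converge to Hopf--Lax solutions of $h_t=\frac14h_x^2$. Deviations from this limit come in two sizes. The variable $\LL(u)-d(u)$ is $(t-s)^{1/3}$ times a GUE Tracy--Widom variable. The tails of that law (see \cite{RRV}) give, for $\alpha>0$,
\begin{align}
\tfrac1N\log\PP\big(\LL_N(u)\ge d(u)+\alpha\big)&\longrightarrow-\frac{4\alpha^{3/2}}{3(t-s)^{1/2}},\label{eq:uptail}\\
\tfrac1{N^2}\log\PP\big(\LL_N(u)\le d(u)-\alpha\big)&\longrightarrow-\frac{\alpha^3}{12(t-s)}.\label{eq:lowtail}
\end{align}
To raise a maximum it is enough to improve one path. To lower it, one has to spoil all paths through a two-dimensional region.

The functional theory at speed $N$ began with the work of Jensen and Varadhan \cite{Jen,Var} on the Totally Asymmetric Simple Exclusion Process (TASEP), for which Quastel and Tsai \cite{QT} proved the full LDP. Das, Dauvergne and Vir\'ag \cite{DDV} proved the speed-$N$ LDP of the directed landscape, at the level of the metric. Right after their main theorem they predict a second principle at speed $N^2$. (In their notation, $N=\e^{-3/2}$.)

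The results at speed $N^2$ that are closest to ours concern discrete models. One-point rates for solvable LPP were computed in \cite{DZ,Joh00}. Olla and Tsai \cite{OT} studied the height function of the TASEP and obtained non-matching functional bounds. For first passage percolation with bounded weights, Basu, Ganguly and Sly \cite{BGS} showed that the one-point rate exists, and Verges \cite{Ver} proved a metric-level LDP with an implicit local rate. Such results do not pass to the landscape, since they concern a different order of limits. Their proofs also rely on Lipschitz bounds and on modifying individual weights, and the landscape offers neither.

In this article we prove the principle predicted in \cite{DDV}. We build on the mechanism identified in \cite{OT}: at speed $N^2$ the cost is paid per unit area and depends only on the local gradient, while changes on thin sets are free and can still move the solution macroscopically.

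\subsection{Statement of the Results}
Let $\Sp$ be the set of continuous $e:\R^4_\uparrow\to\R$ that satisfy \eqref{eq:comp} and the following growth condition. For each $T$ there is a finite nondecreasing $\omega$, with $\omega(0+)=0$, such that
\begin{equation}\label{eq:growth}
|e-d|(x,s;y,t)\le\omega(t-s)\,(1+|x|+|y|),\qquad -T\le s<t\le T.
\end{equation}
Almost surely $\LL_N\in\Sp$. We give $\Sp$ the topology of uniform convergence on compact subsets of $\R^4_\uparrow$.

We next define the rate density. A \textbf{slope} is a vector $\xi=(p,q)\in\R^2$, regarded as the gradient of $px+qt$. Its \textbf{deficit} is $a(\xi):=(\frac14p^2-q)_+$. For $\tau,\lambda>0$ and a compact set $S$ of slopes, put
\[
X_{\tau,\lambda}(p):=\max_{x\in[0,\lambda],\,y\in\R}\big\{\LL(x,0;y,\tau)-p(y-x)\big\},\qquad
E_{\tau,\lambda}(S):=\big\{X_{\tau,\lambda}(p)<q\tau,\ \forall(p,q)\in S\big\}.
\]
Write $S+\delta:=\{(p,q+\delta):(p,q)\in S\}$, and define
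\begin{equation}\label{eq:sigma}
\sigma_0(S):=\inf_{\tau,\lambda>0}\frac{-\log\PP(E_{\tau,\lambda}(S))}{\tau\lambda},\qquad
\sigma(S):=\sup_{\delta>0}\ \sup_{S'\subset S\text{ finite}}\sigma_0(S'+\delta).
\end{equation}
The second formula makes sense for any set $S$, and $\sigma(\emptyset)=0$.

Let $\Omega$ be an open horizontal strip or half-plane. Call $\phi\in\Lloc(\Omega)$ \textbf{regular} if $\partial_x\phi\in\Lloc(\Omega)$ and $\partial_t\phi$ is a Radon measure with nonnegative singular part. We then write $\nabla\phi=(\phi_x,\phi_t)$ for the density of the absolutely continuous part of the gradient. For a finite or countable family $\phi=(\phi_i)$, with $\phi_i\in\Lloc(\Omega_i)$, set $S_\phi(z):=\{\nabla\phi_i(z):\Omega_i\ni z\}$ and
\[
\II(\phi):=\begin{cases}\displaystyle\int_{\R^2}\sigma(S_\phi(z))\,dz,&\text{if every $\phi_i$ is regular},\\ \infty,&\text{otherwise}.\end{cases}
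\]
The rate of a metric is the joint rate of its height functions:
\[
I(e):=\II\big((e(z_0;\cdot))_{z_0\in\mathbb{Q}^2}\big),
\]
where $e(z_0;\cdot)$ is defined on the open half-plane above $z_0$.

\begin{theorem}\label{thm:main}
The function $I:\Sp\to[0,\infty]$ is lower semicontinuous, and the following hold.
\begin{enumerate}
\item[(a)] For every compact $\mathcal{C}\subset\Sp$, $\ \limsup_{N\to\infty}\frac1{N^2}\log\PP(\LL_N\in\mathcal{C})\le-\inf_{\mathcal{C}}I$.
\item[(b)] For every open $\OO\subset\Sp$, $\ \liminf_{N\to\infty}\frac1{N^2}\log\PP(\LL_N\in\OO)\ge-\inf_{\OO}I$.
\end{enumerate}
\end{theorem}

\begin{remark}
Theorem~\ref{thm:main} is a weak LDP, and (a) is false for general closed sets, because upper tails are free at this speed. Indeed, $I(\LL_N)=\infty$ almost surely, since height functions are locally Brownian in space \cite{CH}. Hence there are compact sets $\mathcal{C}_n\subset\{I=\infty\}\cap\{e(0,0;0,1)\ge\log n\}$ with $\PP(\LL_n\in\mathcal{C}_n)=e^{-o(n^2)}$, and their union is closed.
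\end{remark}

Lower-tail events are not compact, so we treat them separately. A \textbf{barrier problem} consists of times $T^-<T^+$ and upper semicontinuous $f,g:\R\to[-\infty,\infty)$, neither identically $-\infty$. We require $f(x)\le C(1+|x|)$, and $g=-\infty$ outside a compact set. On $\Omega:=\R\times(T^-,T^+)$ set
\[
F(z):=\max_x\{f(x)+d(x,T^-;z)\},\qquad G(z):=\max_y\{d(z;y,T^+)+g(y)\}.
\]
Define $F_N,G_N$ in the same way with $\LL_N$ in place of $d$, and let
\[
Y_N:=\max_{x,y}\{f(x)+\LL_N(x,T^-;y,T^+)+g(y)\}.
\]
Thus $Y_N\le0$ says that the rescaled KPZ fixed point started from $f$ ends below $-g$. Call $\phi\in\Lloc(\Omega)$ \textbf{admissible} if for all $R,\e>0$ there is $\eta>0$ such that, for a.e.\ $(x,t)$ with $|x|\le R$,
\[
\phi\ge F-\e\ \text{ when }t<T^-+\eta,\qquad \phi\le-G+\e\ \text{ when }t>T^+-\eta .
\]

\begin{theorem}\label{thm:tail}
For any $k$ barrier problems, indexed by $i=1,\dots,k$,
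\[
\lim_{N\to\infty}\frac1{N^2}\log\PP\big(Y_{N,i}\le0,\ \forall i\big)=-\inf\big\{\II(\phi_1,\dots,\phi_k):\ \phi_i\text{ is admissible for the $i$-th problem}\big\}.
\]
\end{theorem}

This covers all joint lower tails of finitely many values of $\LL_N$. When $k=1$, only one slope enters at each point, and the rate is explicit.

\begin{theorem}\label{thm:const}
\begin{enumerate}
\item[(a)] We have $\sigma(\{\xi\})=\frac{4\sqrt3}{5\pi}a(\xi)^{5/2}$. Hence, for every barrier problem,
\[
\lim_{N\to\infty}\frac1{N^2}\log\PP(Y_N\le0)=-\frac{4\sqrt3}{5\pi}\,\inf_{h}\int_\Omega\Big(\frac14h_x^2-h_t\Big)_+^{5/2}dx\,dt,
\]
where $h$ runs over the regular admissible functions.
\item[(b)] Fix $\alpha>0$. Parametrize $t\in(0,1)$ by $t=\frac14(2-3\cos\theta+\cos^3\theta)$, $\theta\in(0,\pi)$, and set
\[
\ell(t):=\sqrt{\alpha/8}\,\sin^3\theta,\qquad h^*(x,t):=-\frac\alpha2(1-\cos\theta)-\frac{4\cos\theta}{\sin^4\theta}\,x^2 .
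\]
Conditioned on $\LL_N(0,0;0,1)\le-\alpha$, the function $\LL_N(0,0;\cdot)$ converges to $h^*$ in probability, locally uniformly on the lens $\{0<t<1,\ |x|<\ell(t)\}$.
\end{enumerate}
\end{theorem}

After a change of units, the density in (a) agrees with the $5/2$ tail that Derrida and Lebowitz \cite{DL} found by Bethe ansatz for the current of the TASEP on a ring. We do not obtain a closed formula for $\sigma(S)$ when $S$ has several elements.

\subsection{A heuristic of the results}
The discussion here is informal and is not used in the proofs. Call a continuous function $\psi$ a \textbf{potential} for $\LL_N$ if
\[
\LL_N(z;z')\le\psi(z')-\psi(z)
\]
for all pairs in its domain. Height functions are potentials. Admitting a given potential is a property that can be checked on short pairs, and it survives when the landscape is lowered. The first fact lets us cut the plane into boxes where the potential is almost linear, as in the heuristic of \cite[Section~1.2]{OT}. The second lets us glue boxes by the Harris inequality.

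This only keeps $\LL_N$ \emph{below} a target metric. To reach the target we adapt the intermittent construction of \cite{OT}. There, thin slow windows hold back the TASEP at negligible cost. Here, we reserve thin time slabs and place small upper-tail rewards in them, at a cost $e^{-O(N)}$.

For one slope, shear invariance shows that only the deficit matters, and KPZ scaling forces the power $5/2$. One constant remains. We find it by solving the one-point variational problem and comparing the answer with \eqref{eq:lowtail}.

Several other ideas have precedents. Differentiating a limiting metric and correcting it along finitely many paths goes back to \cite{BGS,Ver}. Our regular functions and the duality of Section~\ref{sec:const} come from first-order mean field games \cite{CG}. Optimizers that are quadratic in $x$ on a lens appear in the weak noise theory of the KPZ equation \cite{KMS,LT}.

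\subsection*{Outline}
Section~\ref{sec:prop} collects properties of $\LL$ and $\sigma$. Section~\ref{sec:main} derives Theorems~\ref{thm:main} and~\ref{thm:tail} from Propositions~\ref{prop:up} and~\ref{prop:low}, which are proved in Sections~\ref{sec:up} and~\ref{sec:low}. Section~\ref{sec:const} proves Theorem~\ref{thm:const}.

\subsection*{Convention}
Time runs vertically, and rectangles are closed and axis-parallel. The space and time increments of a pair are $\Delta x$ and $\Delta t$. A pair is \emph{in} a set if both of its endpoints are. The constants $c,C\in(0,\infty)$ may vary but never depend on $N$.

\section{Properties of $\LL$ and $\sigma$}\label{sec:prop}

Besides the facts in the introduction, we use the following results.
\begin{enumerate}
\item[(L1)] \cite[Sections 10 and 13]{DOV} The law of $\LL-d$ is invariant under translations and under the shears $(x,t)\mapsto(x+vt,t)$. For $\kappa>0$, the field $\kappa^{-1}\LL(\kappa^2x,\kappa^3s;\kappa^2y,\kappa^3t)$ has the law of $\LL$. Almost surely, every pair is joined by a geodesic, that is, a continuous path along which $\LL$ is additive.
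\item[(L2)] \cite[Corollary 10.7]{DOV} There is a random variable $\Xi$, with $\PP(\Xi>m)\le Ce^{-cm^{3/2}}$, such that for all $u$,
\[
|\LL(u)-d(u)|\le\Xi\,\Delta t^{1/3}\log^{4/3}\Big(\frac{2(\|u\|+2)}{\Delta t}\Big)\log^{2/3}(\|u\|+2).
\]
\item[(L3)] \cite{DV} Rescaled exponential LPP converges in law to $\LL$, jointly with the geodesics between any finite number of fixed pairs. The geodesics converge uniformly.
\item[(L4)] \cite[Theorem 1.1 and Section 1.1]{DDV} Let $\mu$ be a finite uniform measure on a vertical segment. Let $e_\mu(z;z')$ be the supremum of $\mu(\operatorname{graph}\gamma)-\int\dot\gamma^2$ over $H^1$ paths $\gamma$ from $z$ to $z'$. There is $C_\mu<\infty$ such that $\liminf_N\frac1N\log\PP(\sup_K|\LL_N-e_\mu|<\e)\ge-C_\mu$ for all compact $K$ and $\e>0$.
\end{enumerate}
By (L2), for fixed $T$ and $\e$, the event
\[
\Typ_N(\e):=\big\{(\LL_N-d)(x,s;y,t)\le\e(1+|x|+|y|),\ \forall x,y\in\R,\ -T\le s<t\le T\big\}
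\]
has probability tending to $1$. We always take $T$ large enough to cover the times under discussion.

An event is \textbf{decreasing} if its indicator is a nonincreasing Borel function of countably many values $\LL(u)$. By continuity, $\Typ_N(\e)$ and $E_{\tau,\lambda}(S)$ are decreasing.

\begin{lemma}\label{lem:harris}
Decreasing events $A,A'$ satisfy $\PP(A\cap A')\ge\PP(A)\PP(A')$.
\end{lemma}
\begin{proof}
Passage times are increasing functions of independent weights, so they are positively associated by the Harris inequality. Association of random vectors is preserved under weak limits. Thus (L3) gives the claim for events that involve finitely many values. A decreasing Borel subset of $\R^{\mathbb{N}}$ is approximated from within by down-closures of compact sets. Each of these is a nested intersection of decreasing cylinder sets, and the general case follows.
\end{proof}

The next lemma reverses this inequality for separated rectangles. Its error is multiplicative, so it remains useful for probabilities of order $e^{-N^2}$.

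\begin{lemma}\label{lem:dec}
For $j=1,\dots,n$, let $Q_j$ be a rectangle of height $\tau_j$ and let $M_j>0$. Let $Q_j^+$ be $Q_j$ widened by $\sqrt{M_j\tau_j}$ on the left and right, and assume that the $Q_j^+$ are disjoint. Let $A_j$ be a decreasing event defined in terms of $\LL_N(u)\vee(-M_j)$, for countably many pairs $u$ in $Q_j$. Then, for all large $N$,
\[
\PP(A_1\cap\dots\cap A_n)\le2^n\,\PP(A_1)\cdots\PP(A_n).
\]
\end{lemma}
\begin{proof}
For $u$ in $Q_j$, define $\LL^j(u):=\inf_m\sup\sum_i\LL_N(z_{i-1};z_i)$. The supremum is over chains that join the endpoints of $u$, have rational intermediate points in $Q_j^+$, and have time steps at most $1/m$. Then $\LL^j(u)\le\LL_N(u)$, with equality if a geodesic for $u$ lies in $Q_j^+$. For every $m$, the field $\LL^j$ is measurable with respect to the $\sigma$-algebra $\mathscr{F}_{j,m}$ generated by the pairs in $Q_j^+$ with $\Delta t\le1/m$.

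We claim that $\LL^1,\dots,\LL^n$ are independent; see \cite{Dau} for a closely related statement. Choose $\e$ so that the $\e$-neighborhoods of the $Q_j^+$ are disjoint. Draw a vertical line at distance $\e/2$ on each side of each $Q_j^+$. Call a \emph{fence} the geodesic between the points of such a line at times $i/m$ and $(i+2)/m$, for $i\in\Z$ such that this time interval meets that of $Q_j$. Let $p_m$ be the probability that some fence strays at least $\e/4$ from its line. Since $\LL_N-d$ is bounded on bounded sets, $p_m\to0$ as $m\to\infty$.

In exponential LPP two geodesics cannot cross twice. So if no fence strays, each pair in $Q_j^+$ with $\Delta t\le1/m$ has its geodesic in the $\e$-neighborhood of $Q_j^+$. Passage times restricted to these disjoint neighborhoods are independent. By (L3),
\[
\Big|\EE\prod_jH_j-\prod_j\EE H_j\Big|\le(n+1)p_m
\]
whenever $H_j$ is a $[0,1]$-valued continuous function of finitely many generators of $\mathscr{F}_{j,m}$. By approximation the same holds for all $[0,1]$-valued $\mathscr{F}_{j,m}$-measurable $H_j$. Letting $m\to\infty$ proves the claim.

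Let $A_j'\supset A_j$ be the event obtained by putting $\LL^j$ in place of $\LL_N$. The $A'_j$ are independent and decreasing. Let $B_j$ be the event that $\LL_N\le d+M_j$ for all pairs in $Q_j^+$. It is decreasing, and $\PP(B_j)\ge\frac12$ for large $N$. On $B_j$, a geodesic with endpoints in $Q_j$ that touches a vertical side of $Q_j^+$ has weight at most $-4M_j+2M_j$. Hence $\LL^j\vee(-M_j)=\LL_N\vee(-M_j)$ on $B_j$, so $A_j'\cap B_j\subset A_j$. Lemma~\ref{lem:harris} gives $\PP(A_j')\le2\PP(A_j)$, and the result follows.
\end{proof}

For a rectangle $Q$ and $b>0$, define the event of a \textbf{dip},
\[
\Dip_N(Q,b):=\big\{\LL_N(u)<d(u)-b\,\Delta t^{1/4}\text{ for some pair $u$ in }Q\big\}.
\]

\begin{lemma}\label{lem:dip}
For every $Q$ and $\Lambda<\infty$ there is $b$ such that $\PP(\Dip_N(Q,b))\le e^{-\Lambda N^2}$ for all $N\ge1$.
\end{lemma}
\begin{proof}
Constants here depend on $Q$, and the integer $k$ is bounded below by such a constant. Call a \emph{$k$-link} a pair of points of $2^{-k-1}\Z^2$, in a fixed bounded neighborhood of $Q$, with $2^{-k-1}\le\Delta t\le2^{4-k}$. There are at most $C16^k$ of them. By the Tracy--Widom lower tail, a given $k$-link violates
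\begin{equation}\label{eq:link}
\LL_N\ge d-b'2^{-k/4}
\end{equation}
with probability at most $C\exp(-cb'^3N^22^{k/4})$. For large $b'$, these probabilities sum over all links to at most $e^{-\Lambda N^2}$.

Suppose all links satisfy \eqref{eq:link}, and let $u=(x,s;y,t)$ be in $Q$. Choose $k_0$ with $2^{-k_0}\in(\frac{t-s}{16},\frac{t-s}8]$. For $k\ge k_0$ consider the times $2^{-k}(\lfloor2^ks\rfloor+3)$ and $2^{-k}(\lceil2^kt\rceil-3)$. At each of them pick a point of $2^{-k}\Z^2$ within horizontal distance $2^{-k}$ of the segment $u$. These points form a two-sided chain of links that converges to the endpoints of $u$.

Expand $d$ along this chain in terms of the horizontal displacements from the segment. The linear terms telescope to zero, so the values of $d$ sum to at least $d(u)-C2^{-k_0}$. By \eqref{eq:comp} and continuity, $\LL_N(u)\ge d(u)-C(1+b')(t-s)^{1/4}$.
\end{proof}

Set $V_\eta:=[-\eta,\eta]\times[\eta,2\eta]$, and call $(z;z')$ \textbf{$\eta$-short} if $z'-z\in V_\eta$. Off $\Dip_N(Q,b)$,
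\begin{equation}\label{eq:short}
\LL_N(u)\ge-\eta-b(2\eta)^{1/4}\quad\text{for every $\eta$-short pair $u$ in }Q.
\end{equation}
Bounds of this kind turn integral control of a potential $\psi$ into pointwise control. If $\LL_N\ge-\beta$ on the $\eta$-short pairs that have $z$ as an endpoint, then
\begin{equation}\label{eq:avg}
\frac1{|V_\eta|}\int_{z-V_\eta}\psi-\beta\ \le\ \psi(z)\ \le\ \frac1{|V_\eta|}\int_{z+V_\eta}\psi+\beta .
\end{equation}

\begin{lemma}\label{lem:sigma}
Let $S$ be a finite nonempty set of slopes.
\begin{enumerate}
\item[(a)] For every $\e>0$ there are a compact neighborhood $S^+$ of $S$, a rational $\tau>0$ and $\lambda>0$ such that $\PP(E_{\tau,\lambda}(S^+))\ge\exp(-\tau\lambda(\sigma_0(S)+\e))$. In particular, $\sigma_0(\{\xi_1,\dots,\xi_k\})$ is upper semicontinuous in $(\xi_1,\dots,\xi_k)$.
\item[(b)] The constant $c_*:=\sigma_0(\{(0,-1)\})$ is finite. With $\bar a:=\max_Sa$, both $\sigma_0(S)$ and $\sigma(S)$ lie between $c_*\bar a^{5/2}$ and $|S|\,c_*\bar a^{5/2}$.
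\end{enumerate}
\end{lemma}
\begin{proof}
By (L2), $X_{\tau,\lambda}(p)$ is almost surely continuous in $(\tau,\lambda,p)$.

We start with (b). As $\lambda\downarrow0$, $X_{1,\lambda}(0)$ tends to $\max_y\LL(0,0;y,1)$. This is a positive multiple of a GOE Tracy--Widom variable \cite{Joh03}, so it is below $-1$ with positive probability. Hence $c_*<\infty$. By shear invariance, $X_{\tau,\lambda}(p)-\frac14p^2\tau$ has the law of $X_{\tau,\lambda}(0)$. Together with scaling, this gives
\[
\PP\big(E_{\tau,\lambda}(\{(p,\tfrac14p^2-\kappa^2)\})\big)=\PP\big(E_{\kappa^3\tau,\kappa^2\lambda}(\{(0,-1)\})\big),\qquad\kappa>0.
\]
The lower bound on $\sigma_0(S)$ follows by keeping only a slope of maximal deficit. If $\kappa^2\ge\bar a$, then Lemma~\ref{lem:harris} bounds $\PP(E_{\tau,\lambda}(S))$ below by the $|S|$-th power of the last display. This gives the upper bound. Both bounds pass to $\sigma$.

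For (a), take $(\tau,\lambda)$ nearly optimal in \eqref{eq:sigma}. The event $E_{\tau,\lambda}(S)$ consists of finitely many strict inequalities. On this event they persist under small changes of $\tau$ and of the slopes. Now apply Fatou's lemma.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:tail}}\label{sec:main}

\subsection{Upper bound}\label{sec:mainup}
Both upper bounds rest on the following local estimate, proved in Section~\ref{sec:up}.

\begin{proposition}\label{prop:up}
Let $\psi_N=(\psi_{N,i})_{i\le k}$, where $\psi_{N,i}$ is a random potential for $\LL_N$ on an open horizontal strip or half-plane $\Omega_i$. For every $\phi\in\prod_i\Lloc(\Omega_i)$,
\[
\inf_{\OO\ni\phi}\ \limsup_{N\to\infty}\frac1{N^2}\log\PP(\psi_N\in\OO)\le-\II(\phi),
\]
where $\OO$ runs over the neighborhoods of $\phi$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
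Enumerate $\mathbb{Q}^2=\{z_1,z_2,\dots\}$. The map $e\mapsto(e(z_i;\cdot))_{i\le k}$ is continuous into $\prod_i\Lloc$, and it sends $\LL_N$ to a family of potentials. Apply Proposition~\ref{prop:up} and let $k\to\infty$. Monotone convergence gives
\begin{equation}\label{eq:localup}
\inf_{\OO\ni e}\ \limsup_{N\to\infty}\frac1{N^2}\log\PP(\LL_N\in\OO)\le-I(e).
\end{equation}
A finite cover of $\mathcal{C}$ yields (a). Once (b) is proved, \eqref{eq:localup} is an equality, and this shows that $I$ is lower semicontinuous.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:tail}]
Fix $\Lambda$. Choose $b_n$ so that $\Dip_N([-n,n]^2,b_n)$ has probability at most $e^{-(\Lambda+n)N^2}$, for $n\ge1$. Suppose none of these dips occurs and $Y_{N,i}\le0$ for all $i$. Fix $i$ and drop it from the notation.

The function $F_N$ is a potential on $\Omega$, and $F_N+G_N\le Y_N\le0$. For $|x|\le R$, the maxima that define $F(x,t)$ and $G(x,t)$ are attained in a bounded set. Therefore
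\begin{equation}\label{eq:sandwich}
F-C_R(t-T^-)^{1/4}\le F_N\le-G+C_R(T^+-t)^{1/4},\qquad|x|\le R,
\end{equation}
with deterministic $C_R$. In particular, $F_N$ is locally uniformly bounded.

Let $Q\subset\Omega$ be a rectangle and $\zeta\in V_\eta$. As $\eta\downarrow0$, the difference $F_N(\cdot+\zeta)-F_N$ is at least $-o(1)$ on $Q$ by \eqref{eq:short}, and its integral over $Q$ is $O(\eta)$. So its $L^1(Q)$ norm is $o(1)$, uniformly. Every sufficiently small vector lies in $V_\eta-V_\eta$. By the Kolmogorov--Riesz theorem, $(F_{N,i})_{i\le k}$ belongs to a deterministic compact set $\mathcal{K}_\Lambda\subset\prod_i\Lloc(\Omega_i)$. We may take its elements to obey \eqref{eq:sandwich}, so they are admissible.

Cover $\mathcal{K}_\Lambda$ by finitely many neighborhoods from Proposition~\ref{prop:up}. The dips have total probability at most $e^{-\Lambda N^2}$, and we conclude by letting $\Lambda\to\infty$.
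\end{proof}

\subsection{Lower bound}
The next proposition, proved in Section~\ref{sec:low}, is the remaining half of Theorem~\ref{thm:tail}.

\begin{proposition}\label{prop:low}
Given $k$ barrier problems and admissible $\phi=(\phi_i)_{i\le k}$,
\[
\liminf_{N\to\infty}\frac1{N^2}\log\PP(Y_{N,i}\le0,\ \forall i)\ge-\II(\phi).
\]
\end{proposition}

To deduce Theorem~\ref{thm:main}(b) we need three lemmas. The first reduces compact sets of pairs to finite ones.

\begin{lemma}\label{lem:net}
Let $e\in\Sp$, let $K\subset\R^4_\uparrow$ be compact, and let $\e,\Lambda>0$. There is a finite set $U$ of rational pairs such that, with probability at least $1-e^{-\Lambda N^2}$, for both choices of sign,
\[
\max_K\pm(\LL_N-e)\le\max_U\pm(\LL_N-e)+\e .
\]
\end{lemma}
\begin{proof}
Take $Q$ whose interior contains all endpoints of pairs in $K$, and $b$ from Lemma~\ref{lem:dip}. For rational $\eta>0$ and any $z$, there are $z_\pm\in\eta\Z^2$ such that $(z_-;z)$ and $(z;z_+)$ are $\eta$-short. Off $\Dip_N(Q,b)$, \eqref{eq:comp} and \eqref{eq:short} give
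\[
\LL_N(z_+;z'_-)-o(1)\le\LL_N(z;z')\le\LL_N(z_-;z'_+)+o(1)
\]
as $\eta\downarrow0$, uniformly in $N$ and $(z;z')\in K$. The claim follows from the continuity of $e$.
\end{proof}

\begin{lemma}\label{lem:below}
For $e\in\Sp$, compact $K$ and $\e>0$, $\ \liminf_N\frac1{N^2}\log\PP(\LL_N\le e+\e\text{ on }K)\ge-I(e)$.
\end{lemma}
\begin{proof}
Assume $I(e)<\infty$ and take $U$ from Lemma~\ref{lem:net}, with $\Lambda=I(e)+1$. For $u=(x,s;y,t)\in U$, consider the barrier problem on $(s,t)$ with $f(x)=0$, $g(y)=-e(u)$, and $f,g=-\infty$ elsewhere. Then $Y_N\le0$ means $\LL_N(u)\le e(u)$. By \eqref{eq:comp} and \eqref{eq:growth}, the function $e(x,s;\cdot)$ is admissible. The family of these functions has $\II\le I(e)$. Apply Proposition~\ref{prop:low}.
\end{proof}

The third lemma places a reward at one point of a slab.

\begin{lemma}\label{lem:plant}
Fix $\zeta=(x_0,t_0)$, $r\ge0$ and $\eta',\e'>0$. For $z=(x,t_0-\eta')$ and $z'=(y,t_0+\eta')$, set
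\[
d_r(z;z'):=\max\{d(z;z'),\ d(z;\zeta)+r+d(\zeta;z')\}.
\]
For large $N$, with probability at least $e^{-CN}$, we have $|\LL_N-d_r|(z;z')\le\e'(1+|x|+|y|)$ for all $x,y\in\R$.
\end{lemma}
\begin{proof}
Let $\mu$ be uniform, of mass $r$, on a vertical segment centered at $\zeta$. As the segment shrinks, $e_\mu\to d_r$ locally uniformly in $(x,y)$. Both functions lie between $d$ and $d+r$. So we can fix $\mu$ with $|e_\mu-d_r|\le\frac{\e'}2(1+|x|+|y|)$ for all $x,y$. By (L4), for every $R$ and large $N$, the required bound holds on $\{|x|+|y|\le R\}$ with probability at least $e^{-(C_\mu+1)N}$.

By (L1), the field $(\LL_N-d)(z;z')$ is stationary in $(x,y)$. By scaling and (L2), its absolute value exceeds $m$ somewhere on a given square of side $N^{-1/3}$ with probability at most $Ce^{-cm^{3/2}N}$. Sum this over squares. For large $R$, the probability that $|\LL_N-d|>\frac{\e'}2(|x|+|y|)$ somewhere on $\{|x|+|y|\ge R\}$ is at most $e^{-(C_\mu+2)N}$. Taking also $R\ge2r/\e'$ completes the proof.
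\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Fix $e\in\OO$ with $I(e)<\infty$. By Lemma~\ref{lem:net} it suffices to show, for pairs $u_j=(z_j;z_j')$, $j=1,\dots,J$, and $\e\in(0,1)$, that
\begin{equation}\label{eq:goal}
\liminf_{N\to\infty}\frac1{N^2}\log\PP\big(|\LL_N(u_j)-e(u_j)|\le3\e,\ \forall j\big)\ge-I(e).
\end{equation}

\noindent\textbf{Step 1, chains and slabs.}
By \eqref{eq:growth}, there is a rectangle $Q$ that contains all $z_j,z_j'$ and every $\zeta$ with $e(z_j;\zeta)+e(\zeta;z_j')=e(u_j)$ for some $j$. Take $b$ from Lemma~\ref{lem:dip}, with $\Lambda=I(e)+1$. Choose $\eta$ so small that
\begin{equation}\label{eq:eta}
e(u)-d(u)+3Jb\eta^{1/4}\le\e/J\quad\text{for all $u$ in $Q$ with }\Delta t\le\eta .
\end{equation}
By \eqref{eq:comp}, we can join $z_j$ to $z_j'$ by a chain along which $e$ is additive, with an intermediate point at each intermediate time of a translate of $\eta\Z$. We call it chain $j$, and call its intermediate points \emph{sites}. Choose the translates so that the times of the sites differ from each other and from the times of all $z_j,z'_j$. Let $P\subset Q$ be the set of all sites and endpoints.

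Let $\eta'$ be small. Cut the time axis at the times of the endpoints, and at distance $\eta'$ above and below each site. The slab around a site is called \emph{thin}, and the other slabs between consecutive cuts are called \emph{thick}. The number of slabs does not depend on $\eta'$.

We will take maxima of sums along chains that join two points of $P$ and have one point on each intermediate cut. Each step will have weight at most $d+2(1+|x|+|y|)$, and each step in $Q$ will have weight at least $d-C$, where $C$ depends only on $Q$ and $b$. Compare such a chain with the straight one, and use the quadratic decay of $d$. It follows that all maximizing chains stay in $\{|x|\le R\}$, for some $R$ that does not depend on $\eta'$.

\smallskip\noindent\textbf{Step 2, the thick slabs.}
For $\e'\in(0,1)$, let $\mathcal{G}_N$ be the event that all pairs from the bottom to the top of a thick slab satisfy
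\[
\LL_N\le e+\e'\ \text{ if }|x|,|y|\le R,\qquad\LL_N\le d+1+|x|+|y|,\qquad\LL_N\ge d-b\,\Delta t^{1/4}\ \text{ in }Q .
\]
By Lemmas~\ref{lem:below}, \ref{lem:harris} and~\ref{lem:dip}, $\PP(\mathcal{G}_N)\ge e^{-N^2(I(e)+o(1))}$. The event $\mathcal{G}_N$ depends only on the thick slabs. We work on it from now on.

For pairs in $P$, define $e_0$ by composing, as in \eqref{eq:comp}, the values of $\LL_N$ across thick slabs with the values of $d$ inside thin slabs. Then $e_0(z;\zeta)+e_0(\zeta;z')\le e_0(z;z')$. For small $\eta'$ and $\e'$, Step 1 and \eqref{eq:growth} give
\begin{equation}\label{eq:e0up}
e_0\le e+\e/(J+1)\quad\text{on all pairs in }P.
\end{equation}
At most $3J$ thick slabs separate consecutive points of a chain. Following the straight line and using \eqref{eq:eta}, we get
\begin{equation}\label{eq:e0low}
e_0\ge e-\e/J\quad\text{between consecutive points of each chain}.
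\end{equation}

\smallskip\noindent\textbf{Step 3, the rewards.}
Given rewards $r(\zeta)\ge0$ at the sites, set
\[
e_1(z;z'):=\max\big\{e_0(z;\zeta_1)+r(\zeta_1)+e_0(\zeta_1;\zeta_2)+\dots+r(\zeta_n)+e_0(\zeta_n;z')\big\}.
\]
The maximum is over $n\ge0$ and time-ordered sites strictly between $z$ and $z'$. We choose the rewards in chronological order. For a site $\zeta$ of chain $j$, let
\[
r(\zeta):=\big(e(z_j;\zeta)-e_1(z_j;\zeta)\big)_+ .
\]
Thus $e_1(z_j;\zeta)+r(\zeta)\ge e(z_j;\zeta)$, with equality if $r(\zeta)>0$. Combine this with \eqref{eq:e0low} for the next step of the chain. We find that all rewards are at most $\e/J$, and that $e_1(u_j)\ge e(u_j)-\e/J$.

We next check that the rewards do not accumulate. If $\zeta$ precedes $\zeta'$ on chain $j$ and both have positive rewards, then
\begin{equation}\label{eq:tight}
e_1(\zeta;\zeta')+r(\zeta')\le\big(e_1(z_j;\zeta')+r(\zeta')\big)-\big(e_1(z_j;\zeta)+r(\zeta)\big)=e(\zeta;\zeta').
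\end{equation}
Take an optimal sequence of sites for $e_1(u_i)$. We may drop those with zero reward. Split the rest into blocks: a block starts at the first unused site, and ends at the last site of the sequence that lies on the same chain. There are at most $J$ blocks. Apply \eqref{eq:tight} inside blocks and \eqref{eq:e0up} outside them, and bound the first reward of each block by $\e/J$. By \eqref{eq:comp}, this gives $e_1(u_i)\le e(u_i)+2\e$.

\smallskip\noindent\textbf{Step 4, the thin slabs.}
The rewards are functions of the thick slabs, and the thin slabs are independent of these and of each other. Apply Lemma~\ref{lem:plant} with tolerance $\e'/2$, for $r$ in a finite $\frac{\e'}2$-net of $[0,1]$. Given the thick slabs, with probability at least $e^{-CN}$, we have
\[
|\LL_N-d_{r(\zeta)}|\le\e'(1+|x|+|y|)
\]
across the thin slab of every site $\zeta$. The value $e_1(u_j)$ is the composition of $\LL_N$ across thick slabs with $d_{r(\zeta)}$ across thin ones. By Step 1, $|\LL_N(u_j)-e_1(u_j)|\le\e$ once $\e'$ is small. This proves \eqref{eq:goal}.
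\end{proof}

\section{Upper Bound: Proof of Proposition \ref{prop:up}}\label{sec:up}

Write $-\Gamma$ for the left side in the proposition, and assume $\Gamma<\infty$. We first show that each $\phi_i$ is regular, and then that $\II(\phi)\le\Gamma$.

\subsection{Regularity}
Fix $i$, a rectangle $Q\subset\Omega_i$, a velocity $v\in\R$ and a small $\tau>0$. Write $z^\tau:=z+\tau(v,1)$ and
\[
a_\tau(z):=\Big(-\frac{\phi_i(z^\tau)-\phi_i(z)}\tau-v^2\Big)_+ .
\]
We claim that $a_\tau$ is bounded in $L^{5/2}(Q)$ as $\tau\downarrow0$.

Fix $m\ge1+v^2$ and $s\in[0,2\tau)$. Consider the points $z=(x,t)\in Q$ such that $t\in s+2\tau\Z$, $a_\tau(z)\ge1+v^2$, and both $z$ and $z^\tau$ are Lebesgue points of $\phi_i$. Attach to each the horizontal interval with center $z$ and radius $3\tau\sqrt{a_\tau(z)\wedge m}$. By the Vitali covering lemma there is a finite disjoint subfamily such that every interval meets a chosen one of at least half its radius. Let $z_j$ be the chosen centers, and $a_j:=a_\tau(z_j)\wedge m$. For a.e.\ $s$,
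\begin{equation}\label{eq:vitali}
\sum_{t\in s+2\tau\Z}\int\mathbf{1}_{\{(x,t)\in Q,\ a_\tau\ge1+v^2\}}\,(a_\tau\wedge m)^{5/2}\,dx\le C\tau\sum_ja_j^3,
\end{equation}
with an absolute constant $C$.

We have $\phi_i(z_j^\tau)-\phi_i(z_j)\le-v^2\tau-a_j\tau$. By the Lebesgue point property and Markov's inequality, there are a small ball around the origin and a neighborhood $\OO$ of $\phi$ with the following property. If $\psi_N\in\OO$, then at least half of the vectors $\zeta$ in the ball satisfy
\[
\LL_N(z_j+\zeta;z_j^\tau+\zeta)\le\psi_{N,i}(z_j^\tau+\zeta)-\psi_{N,i}(z_j+\zeta)\le-v^2\tau-\tfrac12a_j\tau,\qquad\forall j.
\]
Fubini's theorem and translation invariance give
\[
\PP(\psi_N\in\OO)\le2\,\PP\big(\LL_N(z_j;z_j^\tau)\le-v^2\tau-\tfrac12a_j\tau,\ \forall j\big).
\]
Apply Lemma~\ref{lem:dec}, with $M_j=2a_j\tau$, to the rectangles of half-width $\tau\sqrt{a_j}$ and height $\tau$ whose bottom sides are centered at $z_j$. The widened rectangles are disjoint. By \eqref{eq:lowtail}, we obtain $\Gamma\ge\frac1{96}\tau^2\sum_ja_j^3$. Insert this into \eqref{eq:vitali}, integrate over $s$, and let $m\to\infty$. The result is
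\[
\int_Qa_\tau^{5/2}\le C\Gamma+(1+v^2)^{5/2}|Q|,
\]
as claimed.

Let $a_0$ be a weak limit point of $a_\tau$. Then $\partial_t\phi_i+v\partial_x\phi_i+v^2+a_0$ is a nonnegative distribution in the interior of $Q$. So for every $v$, $\partial_t\phi_i+v\partial_x\phi_i$ is a Radon measure on $\Omega_i$ with nonnegative singular part. Taking $v=\pm1$ shows that $\phi_i$ has locally bounded variation. Letting $v\to\pm\infty$ shows that $\partial_x\phi_i$ has no singular part. Taking $v=0$ now shows that $\phi_i$ is regular.

\subsection{The cost of a small box}
A function of locally bounded variation is differentiable in the $L^1$ sense at a.e.\ point, with gradient $\nabla\phi_i$ \cite[Section 6.1]{EG}. That is, for a.e.\ $z\in\Omega_i$,
\begin{equation}\label{eq:diff}
r^{-1}\big(\phi_i(z+r\zeta)-\phi_i(z)\big)\longrightarrow\nabla\phi_i(z)\cdot\zeta\quad\text{in }\Lloc(d\zeta),\text{ as }r\downarrow0 .
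\end{equation}
Fix $\delta\in(0,1)$ and $B<\infty$. Let $\Theta(z):=\sigma_0(S_\phi(z)+\delta)$ if $z$ and all slopes in $S_\phi(z)$ have norm at most $B$, and $\Theta(z):=0$ otherwise. By Lemma~\ref{lem:sigma}, $\Theta$ is bounded and measurable.

Choose $W$ so that $-w^2+1+(1+B)|w|\le-B$ whenever $|w|\ge W$, and set $M:=BW+B+1$. For $\lambda>0$, define
\[
Q_1:=[-W,\lambda+W]\times[0,1],\qquad Q_2:=[-W-1,\lambda+W+1]\times[-\delta,1+\delta],
\]
and let $Q_3$ be $Q_2$ widened by $\sqrt{3M}$ on both sides.

Take a point $z$ with $\Theta(z)>0$ at which \eqref{eq:diff} holds for all $\Omega_i\ni z$. For small $r$, set $\LL'(\zeta;\zeta'):=r^{-1}\LL_N(z+r\zeta;z+r\zeta')$. This has the law of $\LL_{Nr}$. Consider the decreasing events
\begin{align*}
A'&:=\big\{\LL'(x,0;y,1)\le p(y-x)+q+\tfrac\delta2,\ \ \forall x\in[0,\lambda],\ |y-x|\le W,\ (p,q)\in S_\phi(z)\big\},\\
A''&:=\big\{\LL'(u)<-\tfrac\delta{10}\text{ for some $\eta$-short pair $u$ in }Q_2\big\}.
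\end{align*}
Both are determined by $\LL'\vee(-M)$ on pairs in $Q_2$.

By Lemma~\ref{lem:dip} and \eqref{eq:short}, we can fix $\eta\le\delta/(20(1+B))$, independent of $z$ and $r$, such that $\PP(A'')\le\exp(-N^2r^2\lambda\sup\Theta)$ for large $N$. To bound $\PP(A')$, intersect $A'$ with the decreasing event
\[
\big\{\LL'(x,0;y,1)\le-(y-x)^2+1+|y-x|,\ \forall x\in[0,\lambda],\ y\in\R\big\},
\]
whose probability tends to $1$. By the choice of $W$, the intersection is contained in a translate of $E_{Nr,Nr\lambda}(S_\phi(z)+\delta)$. Since $\sigma_0$ is an infimum over all box sizes, Lemma~\ref{lem:harris} gives, for large $N$,
\begin{equation}\label{eq:box}
\PP(A'\cup A'')\le3\exp\big(-N^2r^2\lambda\,\Theta(z)\big).
\end{equation}

We next show that $\psi_N\in\OO$ implies $A'\cup A''$, if first $r$ and then $\OO$ are small enough. The function $r^{-1}(\psi_{N,i}(z+r\zeta)-\phi_i(z))$ is a potential for $\LL'$. By \eqref{eq:diff}, we can make it as close as we wish to $\nabla\phi_i(z)\cdot\zeta$ in $L^1(Q_2)$. Off $A''$, \eqref{eq:avg} then shows that the two functions differ by at most $\delta/4$ everywhere on $Q_1$. The defining inequality of a potential gives $A'$.

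\subsection{Summing over boxes}
By the Vitali covering theorem, applied at Lebesgue points of $\Theta$, there are finitely many $(z_j,r_j)$ as above such that the rectangles $z_j+r_jQ_3$ are disjoint and
\[
\sum_jr_j^2|Q_3|\,\Theta(z_j)\ge\int\Theta-\delta .
\]
Apply Lemma~\ref{lem:dec} to the rectangles $z_j+r_jQ_2$, with $M_j=Mr_j$, and use \eqref{eq:box}. This gives
\[
\Gamma\ge\frac\lambda{|Q_3|}\Big(\int\Theta-\delta\Big).
\]
As $\lambda\to\infty$, the prefactor tends to $(1+2\delta)^{-1}$. Now let $B\to\infty$ and $\delta\downarrow0$. By monotone convergence, $\Gamma\ge\II(\phi)$.\qed

\section{Lower Bound: Proof of Proposition \ref{prop:low}}\label{sec:low}

Assume $\II(\phi)<\infty$. By Lemma~\ref{lem:sigma}(b), each $c_*a(\nabla\phi_i)^{5/2}$ is integrable on $\Omega_i$.

\smallskip\noindent\textbf{Step 1, localization and tilting.}
On $\Typ_N(1)$ we have $F_{N,i}\le C(1+|x|)$ and $G_{N,i}\le C-cx^2$ on $\Omega_i$. Fix $R$ such that, on this event,
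\begin{equation}\label{eq:far}
F_{N,i}+G_{N,i}<0\quad\text{for }|x|\ge R\text{ and all }i.
\end{equation}
For small $\beta>0$, let $\chi_i(t)$ rise from $0$ to $\beta$, with slope $1$, on an interval in the middle of $(T_i^-,T_i^+)$, and be constant elsewhere. Put $\tilde\phi_i:=\phi_i-\chi_i$. Within $\{|x|\le R\}$, the slopes change only on a set of measure at most $2Rk\beta$, and deficits grow by at most $1$. By Lemma~\ref{lem:sigma}(b),
\[
\II_\beta:=\int_{|x|\le R}\sigma(S_{\tilde\phi}(z))\,dz\quad\text{satisfies}\quad\limsup_{\beta\downarrow0}\II_\beta\le\II(\phi).
\]
So it suffices to fix $\beta$ and prove the bound with $\II_\beta$.

Fix $\e>0$ with $\e(6+T_i^+-T_i^-)<\beta$ for all $i$. For $|x|\le R$, only a bounded range of endpoints matters in the maxima defining $F_i$ and $G_i$, even after adding $1+|x|+|y|$ to $d$. Hence there is $\e'\le1$ such that, on $\Typ_N(\e')$,
\begin{equation}\label{eq:near}
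F_{N,i}\le F_i+\e,\qquad G_{N,i}\le G_i+\e\qquad\text{for }|x|\le R .
\end{equation}

\smallskip\noindent\textbf{Step 2, mollification.}
Choose a small $\eta$ such that the admissibility inequalities hold with $(R+1,\e,3\eta)$ in place of $(R,\e,\eta)$. Let
\[
D_i:=[-R,R]\times[T_i^-+\eta,\,T_i^+-\eta],\qquad D:=\textstyle\bigcup_iD_i .
\]
Let $\varphi_i$ be the mollification of $\tilde\phi_i$ at a small scale. Since $F_i$ and $G_i$ are continuous, on $D_i$ we have
\begin{equation}\label{eq:ends}
\varphi_i\ge F_i-2\e\ \text{ for }t\le T_i^-+2\eta,\qquad\varphi_i\le-G_i-\beta+2\e\ \text{ for }t\ge T_i^+-2\eta .
\end{equation}
For $z\in D$, put $S(z):=\{\nabla\varphi_i(z):D_i\ni z\}+\e$.

As the scale tends to zero, $\nabla\varphi_i\to\nabla\tilde\phi_i$ a.e. The deficit $a$ is convex and nonincreasing in $q$, and $\tilde\phi_i$ is regular. By Jensen's inequality, $a(\nabla\varphi_i)$ is at most the mollification of $a(\nabla\tilde\phi_i)$. By Lemma~\ref{lem:sigma}(b), the functions $\sigma_0(S(\cdot))$ are therefore uniformly integrable on $D$. Using the upper semicontinuity of $\sigma_0$ and Fatou's lemma, we fix the scale so that
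\[
\int_D\sigma_0(S(z))\,dz\le\II_\beta+\e .
\]

\smallskip\noindent\textbf{Step 3, a piecewise homogeneous environment.}
The function $\sigma_0(S(\cdot))$ is bounded and upper semicontinuous on $D$, because the $D_i$ are closed. Choose a continuous $\Theta$ on $\R^2$ that dominates it on $D$, with $\int_D\Theta\le\II_\beta+2\e$. By Lemma~\ref{lem:sigma}(a), each point of $D$ has an open neighborhood and a triple $(S^+,\tau,\lambda)$, with $\tau$ rational, such that for all $z$ in that neighborhood,
\begin{equation}\label{eq:cell}
S(z)\subset S^+\ \text{ if }z\in D,\qquad\PP(E_{\tau,\lambda}(S^+))\ge\exp\big(-\tau\lambda(\Theta(z)+2\e)\big).
\end{equation}
Take a fine square grid and slightly enlarge the squares that meet $D$. This gives a finite cover of $D$ by open squares $B$, each contained in one such neighborhood, with
\[
\sum_B|B|\,\big(\sup_B\Theta+2\e\big)\le\II_\beta+C\e .
\]
Here $C$ depends only on $R$ and the times $T_i^\pm$. Write $(S_B^+,\tau_B,\lambda_B)$ for the triple attached to $B$.

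For each $B$, tile the plane by the cells $[j\lambda_B,(j+1)\lambda_B]\times[m\tau_B,(m+1)\tau_B]$, where $j,m\in\Z$. On every cell that meets $NB$, impose the corresponding translate of $E_{\tau_B,\lambda_B}(S^+_B)$. Let $\mathcal{A}_N$ be the intersection of all these events with $\Typ_N(\e')$. The square $B$ contributes $(1+o(1))N^2|B|/(\tau_B\lambda_B)$ cells. Cells of different squares may overlap, but all the events are decreasing. By Lemma~\ref{lem:harris} and \eqref{eq:cell},
\begin{equation}\label{eq:AN}
\liminf_{N\to\infty}\frac1{N^2}\log\PP(\mathcal{A}_N)\ge-\II_\beta-C\e .
\end{equation}

\smallskip\noindent\textbf{Step 4, following a geodesic.}
We show that, for large $N$, the event $\mathcal{A}_N$ implies $Y_{N,i}\le0$ for every $i$. Suppose instead that $Y_{N,i}>0$, and let $\gamma$ be a geodesic between points that attain $Y_{N,i}$. Along $\gamma$ we have $F_{N,i}+G_{N,i}=Y_{N,i}$, so $\gamma$ stays in $\{|x|\le R\}$ by \eqref{eq:far}. For interior points $z,z'$ of $\gamma$, with $z$ earlier,
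\begin{equation}\label{eq:split}
Y_{N,i}=F_{N,i}(z)+\LL_N(z;z')+G_{N,i}(z').
\end{equation}
The right side is at most $C+d(z;z')$. Hence $|\Delta x|\le C\sqrt{\Delta t}$ along $\gamma$, with a deterministic $C$.

Let $\tau_*$ be a common integer multiple of the rational numbers $\tau_B$. Cut $\gamma$ at the times in $\frac{\tau_*}N\Z\cap[T_i^-+\eta,T_i^+-\eta]$. The pieces between consecutive cuts have diameter $O(N^{-1/2})$. So for large $N$, each of them lies in $D_i\cap B$ for a single square $B$. Cut such a piece further into steps $(z;z')$ of duration $\tau_B/N$.

By the mean value theorem, $\varphi_i(z')-\varphi_i(z)=\nabla\varphi_i(\zeta)\cdot(z'-z)$ for some $\zeta\in D_i\cap B$. By \eqref{eq:cell}, the slope $\nabla\varphi_i(\zeta)+(0,\e)$ belongs to $S_B^+$. The point $Nz$ lies on the bottom of a cell that meets $NB$, and the event imposed on that cell gives
\[
\LL_N(z;z')\le\varphi_i(z')-\varphi_i(z)+\e\,\Delta t .
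\]
Since $\LL_N$ is additive along $\gamma$, the same inequality holds from the first cut to the last. Insert it into \eqref{eq:split}, and use \eqref{eq:near} and \eqref{eq:ends}. We obtain
\[
Y_{N,i}\le-\beta+6\e+\e(T_i^+-T_i^-)<0,
\]
a contradiction. Letting $\e\downarrow0$ and then $\beta\downarrow0$ in \eqref{eq:AN} completes the proof.\qed

\section{The One-Point Problem: Proof of Theorem \ref{thm:const}}\label{sec:const}

By Lemma~\ref{lem:sigma}(b), $\sigma(\{\xi\})=c_*a(\xi)^{5/2}$. To find $c_*$, consider the barrier problem on $\Omega=\R\times(0,1)$ with $f(0)=0$, $g(0)=\alpha$, and $f,g=-\infty$ elsewhere. Here $F=-x^2/t$ and $-G=-\alpha+x^2/(1-t)$. Theorem~\ref{thm:tail} and \eqref{eq:lowtail} give
\begin{equation}\label{eq:match}
c_*\,\inf_h\int_\Omega a(\nabla h)^{5/2}=\frac{\alpha^3}{12},
\end{equation}
where $h$ runs over the regular admissible functions. The next lemma evaluates the infimum.

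\begin{lemma}\label{lem:opt}
The infimum in \eqref{eq:match} equals $\frac{5\pi}{48\sqrt3}\alpha^3$. It is attained by $h^*$, and every minimizer agrees with $h^*$ a.e.\ on the lens.
\end{lemma}
\begin{proof}
Write $h_0(t):=-\frac\alpha2(1-\cos\theta)$. From $dt=\frac34\sin^3\theta\,d\theta$ we compute
\[
h^*=h_0-\frac{\ell'}{\ell}x^2,\qquad h_0'=\ell\ell''=-\frac{2\alpha}{3\sin^2\theta}.
\]
It follows that $\frac14(h_x^*)^2-h_t^*=-h_0'+\frac{\ell''}\ell x^2$ on all of $\Omega$. Thus
\[
a^*:=a(\nabla h^*)=\frac{2\alpha}{3\sin^2\theta}\Big(1-\frac{x^2}{\ell^2}\Big)_+ .
\]
The function $\ell$ is concave and vanishes at $0$ and $1$, so $-\frac1{1-t}\le\frac{\ell'}\ell\le\frac1t$. Since $h_0(0+)=0$ and $h_0(1-)=-\alpha$, the function $h^*$ is admissible. Using $\int_{-1}^1(1-y^2)^{5/2}dy=\frac{5\pi}{16}$, we find
\[
\int_\Omega(a^*)^{5/2}=\Big(\frac{2\alpha}3\Big)^{5/2}\Big(\frac\alpha8\Big)^{1/2}\cdot\frac{5\pi}{16}\cdot\frac34\int_0^\pi\sin\theta\,d\theta=\frac{5\pi}{48\sqrt3}\,\alpha^3 .
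\]

Set $\rho:=(a^*)^{3/2}$. This is a constant multiple of $\ell^{-1}(1-x^2/\ell^2)_+^{3/2}$. So $\rho$ is $C^1$ on $\Omega$, has constant mass, and solves $\rho_t+(\rho v)_x=0$ with $v:=\frac{\ell'}\ell x=-\frac12h_x^*$.

Let $h$ be regular and admissible, with $a:=a(\nabla h)\in L^{5/2}(\Omega)$. Put $w:=h-h^*$ and $m(t):=\int w\rho\,dx$. We have $h_t\ge\frac14h_x^2-a$, and on the lens $h_t^*=\frac14(h_x^*)^2-a^*$. The singular part of $\partial_th$ is nonnegative. Hence, in the sense of distributions,
\begin{equation}\label{eq:dual}
m'\ge\int\rho\,(w_t+vw_x)\,dx\ge\int\rho\,\big(\tfrac14w_x^2+a^*-a\big)\,dx .
\end{equation}
At both ends of $(0,1)$, the quantities $\ell\ell'$ and $\ell^2/(t(1-t))$ tend to zero. Admissibility therefore gives $\liminf_{t\downarrow0}m\ge0\ge\limsup_{t\uparrow1}m$, as essential limits. Integrating \eqref{eq:dual} yields
\[
\int_\Omega\rho\,(a-a^*)\ge\frac14\int_\Omega\rho\,w_x^2\ge0 .
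\]
By convexity, $a^{5/2}\ge(a^*)^{5/2}+\frac52\rho(a-a^*)$, with equality only where $a=a^*$. So $h^*$ is a minimizer.

For any minimizer $h$ we must have $a=a^*$, and then $w_x=0$ on the lens. Now \eqref{eq:dual} says that $m$ is nondecreasing, and the boundary inequalities force $m=0$. Thus $w=0$ a.e.\ on the lens.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:const}]
By \eqref{eq:match} and Lemma~\ref{lem:opt}, $c_*=\frac1{12}\cdot\frac{48\sqrt3}{5\pi}=\frac{4\sqrt3}{5\pi}$. Together with Theorem~\ref{thm:tail}, this proves (a).

For (b), note that $F_N=\LL_N(0,0;\cdot)$. Fix $\Lambda>\alpha^3/12$, a compact subset $K$ of the lens, and $\e>0$. Take $\mathcal{K}_\Lambda$ from Section~\ref{sec:mainup}. The set
\[
\big\{h\in\mathcal{K}_\Lambda:\ \|h-h^*\|_{L^1(K)}\ge\e\big\}
\]
is compact, and by Lemma~\ref{lem:opt} each of its elements has $\II(h)>\alpha^3/12$. Proposition~\ref{prop:up} and a finite cover give
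\[
\limsup_{N\to\infty}\frac1{N^2}\log\PP\big(Y_N\le0,\ \|F_N-h^*\|_{L^1(K)}\ge\e\big)<-\frac{\alpha^3}{12}.
\]
By \eqref{eq:lowtail}, $F_N\to h^*$ in $\Lloc$ of the lens, in conditional probability. Finally, let $Q$ be a rectangle containing the lens. By Lemma~\ref{lem:dip}, for large $b$ the conditional probability of $\Dip_N(Q,b)$ tends to zero. Then \eqref{eq:short}, \eqref{eq:avg} and the continuity of $h^*$ make the convergence locally uniform.
\end{proof}

\end{document}
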